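# Polynomially bounded independence fools polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(d/\varepsilon)^{O(1)}$-wise independence $\varepsilon$-fools every degree-$d$ polynomial threshold function on $\{\pm1\}^n$. The previous bound was doubly exponential in $d$. This gives a pseudorandom generator with seed length $(d/\varepsilon)^{O(1)}\log n$, where earlier generators on the cube needed a seed exponential in $d$. The result extends to arbitrary Boolean functions of several threshold functions.

## 1. Introduction

A degree-$d$ *polynomial threshold function* (PTF) is a function $\operatorname{sgn}p$, where $p$ is a real polynomial of degree at most $d$ and $\operatorname{sgn}0=1$. A distribution $\mu$ on $\Omega=\{\pm1\}^n$ is *$k$-wise independent* if every set of at most $k$ coordinates is uniformly distributed. It *$\varepsilon$-fools* $f$ if $|\mathbb E_\mu f-\mathbb Ef|\le\varepsilon$, where $\mathbb E$ is the uniform expectation.

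By linear programming duality [Baz], all $k$-wise independent distributions $\varepsilon$-fool $f$ if and only if there are polynomials $f_\pm$ of degree at most $k$ with
$$f_-\le f\le f_+,\qquad \mathbb E|f_\pm-f|\le\varepsilon. \tag{1}$$
So the question of how much independence fools PTFs is a Beurling–Selberg problem. It asks for one-sided approximations whose Fourier transforms are supported in a Hamming ball.

### Previous results

- **Bounded independence.** For $d=1$, $k=\tilde O(\varepsilon^{-2})$ suffices, by Diakonikolas, Gopalan, Jaiswal, Servedio and Viola [DGJSV]. For $d=2$, $k=\tilde O(\varepsilon^{-9})$ suffices, by Diakonikolas, Kane and Nelson [DKN]. For general $d$ the best bound I know of is Kane's $k=O_d(\varepsilon^{-2^{O(d)}})$ [K1]. It is proved there for Gaussians, and the extension to the cube is discussed. The known lower bound is $\Omega(d^2/\varepsilon^2)$; see [K3].
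- **Other generators on the cube.** Meka and Zuckerman [MZ] achieve seed length $(d/\varepsilon)^{O(d)}\log n$, the bound still quoted in [QYZZ]. Kane [K2] achieves $O_d(\varepsilon^{-11.1}\log n)$, with a worse dependence on $d$. Neither is nontrivial for $d\ge\log_2 n$.
- **Other generators in Gaussian space.** Here seed length polynomial in $d$ is known [OST, KM, YZ]. Those generators add many independent pseudorandom Gaussian vectors. They do not apply to the cube or to arbitrary $k$-wise independent distributions.

### New results

**Theorem.** *There is an absolute constant $C$ with the following property. Let $s,d\ge1$ and $0<\varepsilon\le1/2$. Let $p_1,\dots,p_s$ be real polynomials of degree at most $d$, and let $G:\{\pm1\}^s\to\{0,1\}$ be arbitrary. If $k\ge(sd/\varepsilon)^C$, then every $k$-wise independent distribution on $\{\pm1\}^n$ $\varepsilon$-fools*
$$f=G(\operatorname{sgn}p_1,\dots,\operatorname{sgn}p_s).$$

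**Corollary.**

1. *There is an explicit generator that $\varepsilon$-fools degree-$d$ PTFs on $\{\pm1\}^n$ with seed length $(d/\varepsilon)^{O(1)}\log n$. For constant $\varepsilon$ it is nontrivial up to degree $n^{\Omega(1)}$.*
2. *For every $p$ of degree at most $d$ on $\mathbb R^n$, there are polynomials $f_-\le\mathbf 1_{p\ge0}\le f_+$ of degree $(d/\varepsilon)^{O(1)}$ such that $f_+-f_-$ has standard Gaussian mean at most $\varepsilon$. Hence matching the Gaussian moments up to this degree fools degree-$d$ PTFs.*
3. *A linear threshold of $\mathrm{AC}^0$ circuits of constant depth, with $S$ wires in total, is $\varepsilon$-fooled by $(\varepsilon^{-1}\log S)^{O(1)}$-wise independence.*

For comparison with part 3, the generator of Servedio and Tan [ST] has seed length $2^{O(\sqrt{\log S})}$ at constant error. I have not optimized $C$, and I do not determine whether $k=O(d^2/\varepsilon^2)$ suffices.

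### Method

The plan resembles the subordination method of Gonçalves, Kelly and Madrid [GKM], which builds on [CLV]. There one solves the band-limited approximation problem at each scale and then integrates over the scale parameter, which preserves the band limit. We use none of their theorems.

Here the scale is the approximate value $t$ of $p$. The polynomial $1-p/t$ is a one-sided certificate: it is small where $p\approx t$, and at least $1$ where $p$ has the opposite sign. We approximate $\mathbf 1_{p>0}$ by a sum $\sum_{t>0}a_t$, where $a_t$ lives mostly on $\{p\approx t\}$ and has exponentially small Fourier tails.

The main difficulty is that $\|p\|_2/t$ can be arbitrarily large. Multiplying by $p/t$ could therefore amplify the error made in truncating $a_t$ without bound. Proposition 5 overcomes this. Sections 3 and 4 supply the structure it needs, and Section 6 sums over the scales.

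## 2. Notation and standard tools

Norms and unmarked probabilities refer to the uniform measure, and $\|\cdot\|=\|\cdot\|_2$. The letters $C,c$ denote positive absolute constants. We write $\operatorname{Inf}_i f=\sum_{S\ni i}\hat f(S)^2$ and $\operatorname{Inf}f=\sum_i\operatorname{Inf}_if$, so that
$$\operatorname{Var}f\le\operatorname{Inf}f\le\deg(f)\|f\|^2.$$

For $I\subseteq[n]$, let $\mathcal C(I,x)$ be the subcube of points that agree with $x$ outside $I$. Let $A_If(x)$ and $V_If(x)$ be the mean and variance of $f$ on it. A function or set is *$I$-invariant* if it does not depend on the coordinates in $I$. The notation $I\sim\delta$ means that $I$ contains each coordinate independently with probability $\delta$.

Besides the Chernoff and Paley–Zygmund inequalities, the proof of the theorem uses three known facts. The first two are forms of hypercontractivity [OD, Chapters 9–10].

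**(H1)** If $q\ge2$, then $\|f\|_q\le(q-1)^{\deg(f)/2}\|f\|$.

**(H2)** If $x,x'$ are $\rho$-correlated uniform points, then $\mathbb E f(x)g(x')\le\|f\|_{1+|\rho|}\|g\|_{1+|\rho|}$.

The third combines the invariance principle [MOO, Theorem 2.1] with the Carbery–Wright inequality [CW, Theorem 8].

**(AC)** If $f$ is nonconstant, $\deg f\le d$, and $\operatorname{Inf}_if\le\eta\operatorname{Var}f$ for all $i$, then
$$\mathbb P(|f|\le\kappa\|f\|)\le Cd\,(\kappa^{1/d}+\eta^{1/(8d)}).$$

Fix $d\ge1$ and $0<\varepsilon\le1/10$. Call a quantity *polynomial* if it is at most $(d/\varepsilon)^C$, and *exponential* if it is at most $\exp((d/\varepsilon)^C)$. An exponential quantity raised to a polynomial power is exponential. These bounds never depend on $n$ or on the coefficients of $p$.

Adding a small positive constant to $p$ preserves its sign on $\Omega$. We therefore assume that $p$ is nowhere zero.

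## 3. Random restrictions

The first lemma is a vector-valued form of the influence bound for rational functions in [Gre], attributed there to GPT-6 Pro. Its key idea is to multiply the space of low-degree polynomials by a nonvanishing weight and count dimensions. That idea comes from [Gre] and from OpenAI's proof of the Gotsman–Linial conjecture, which is reported there.

**Lemma 1.** *Let $P$ be a nowhere zero map from $\{\pm1\}^M$ to a Euclidean space, with coordinates of degree at most $d$. For a uniformly random edge $(x,x')$,*
$$\mathbb E\sin^2\angle(P(x),P(x'))\le 4d/\sqrt M.$$

*Proof.* Let $A$ be the matrix with entries $\cos\angle(P(x),P(x'))$ on adjacent pairs and $0$ elsewhere. The adjacency matrix of the cube has eigenvalue $M-2j$ on characters of degree $j$. If $\deg f\le j$ and $g=|P|f$, then summing over ordered adjacent pairs gives
$$g^{\mathsf T}Ag=\sum_{x\sim x'}\langle (Pf)(x),(Pf)(x')\rangle\ge(M-2j-2d)\,g^{\mathsf T}g.$$
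The map $f\mapsto g$ is injective. By the min–max principle, each eigenvalue of $A$ is at least the corresponding eigenvalue of the adjacency matrix minus $2d$.

The adjacency eigenvalues are distributed as a sum $S$ of $M$ independent signs. The spectrum of $A$ is symmetric because the cube is bipartite. Hence
$$M\,\mathbb E\cos^2\angle(P(x),P(x'))=2^{-M}\operatorname{tr}A^2\ge\mathbb E(|S|-2d)_+^2\ge M-4d\sqrt M.\qquad\square$$

The next lemma says that a random restriction makes $p$ nearly constant relative to its own size. Such statements were known on the cube with superpolynomial dependence on $d$ [KKL], and in Gaussian space with polynomial dependence [OST, KM].

**Lemma 2.** *If $p$ is nowhere zero, $\deg p\le d$ and $0<\delta\le1/2$, then*
$$\mathbb E_{I\sim\delta,\,x}\ \frac{V_Ip(x)}{V_Ip(x)+(A_Ip(x))^2}\le Cd^5\delta^{1/4}.$$

*Proof.* We hash the coordinates into blocks, as in Peres's proof of the noise stability of halfspaces. Put $b=2d^2$ and $M=\lfloor b/\delta\rfloor$. Choose $x$ uniformly. Choose $h:[n]\to\{0,\dots,M\}$ with independent values, each $j\ge1$ having probability $\delta/b$. With $y_0=1$, define
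$$q(y)=p\big((x_iy_{h(i)})_i\big),\qquad y\in\{\pm1\}^M.$$
This polynomial is nowhere zero and has degree at most $d$. Its law is invariant under permutations and sign changes of the variables. Let $q_l$ be its restriction to $y_{l+1}=\dots=y_M=1$, and put
$$\Delta(u)=\frac{\operatorname{Inf}u}{\|u\|^2},\qquad r_l=\mathbb E\frac{\operatorname{Inf}_1q_l}{\|q_l\|^2}=\frac{\mathbb E\Delta(q_l)}l\le\frac dl.$$

*Step 1: bounding $r_b$.* Let $l\le M/2$, and let $u,u'$ be the restrictions of $q_{l+1}$ to $y_{l+1}=\pm1$. View $q$ as a function of its last $M-l$ variables with values in $L^2(\{\pm1\}^l)$. Lemma 1 and symmetry give
$$\mathbb E\sin^2\angle(u,u')\le\sigma:=6d/\sqrt M.$$

On polynomials of degree at most $d$, $\Delta$ is the Rayleigh quotient of an operator with spectrum in $[0,d]$. The difference of the projections onto $u$ and $u'$ has nonzero eigenvalues $\pm\sin\angle(u,u')$. Therefore
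$$|\Delta(u)-\Delta(u')|\le d\sin\angle(u,u').$$

Put $\beta=(\|u\|^2-\|u'\|^2)/(\|u\|^2+\|u'\|^2)$. Cauchy–Schwarz gives $\beta^2\le4\operatorname{Inf}_{l+1}(q_{l+1})/\|q_{l+1}\|^2$, so $\mathbb E\beta^2\le4r_{l+1}$. Also
$$lr_l=\mathbb E\frac{\Delta(u)+\Delta(u')}2,\qquad lr_{l+1}=\mathbb E\frac{(1+\beta)\Delta(u)+(1-\beta)\Delta(u')}2.$$
Thus $r_l\le r_{l+1}+(d/l)\sqrt{\sigma r_{l+1}}$, and so $\sqrt{r_l}\le\sqrt{r_{l+1}}+d\sqrt\sigma/(2l)$. Summing over $b\le l<\lfloor M/2\rfloor$ gives
$$r_b\le Cd^3M^{-1/2}\log^2M\le Cd^3\delta^{1/4}.$$
With $Y=\operatorname{Var}q_b$, we conclude that
$$\mathbb E\big[Y/\|q_b\|^2\big]\le br_b\le Cd^5\delta^{1/4}.\tag{2}$$

*Step 2: passing to a full subcube.* The set $I=h^{-1}(\{1,\dots,b\})$ satisfies $I\sim\delta$. Condition on $I$ and on $x$ outside $I$. Let $f$ be the resulting restriction of $p$, and put $f_0=f-\mathbb Ef$ and $v=\|f_0\|^2$. We may assume $v>0$.

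A nonconstant monomial becomes constant in $y$ with probability at most $1/b$. Orthogonality in $x_I$ therefore gives $\mathbb EY\ge v/2$.

Next, $Y\le\mathbb E_yf_0((x_iy_{h(i)})_{i\in I})^2$. For fixed $y,y'\in\{\pm1\}^b$, the two corresponding points of $\{\pm1\}^I$ are $\rho$-correlated, with $\rho=\langle y,y'\rangle/b$. By (H2) and (H1),
$$\mathbb EY^2\le\mathbb E_\rho\|f_0\|_{2+2|\rho|}^4\le v^2\,\mathbb Ee^{4d|\rho|}\le2e^{8d^2/b}v^2=2e^4v^2.$$
Paley–Zygmund gives $\mathbb P(Y\ge v/4)\ge c$. Since $\mathbb E\|q_b\|^2=\|f\|^2$, Markov's inequality gives $\|q_b\|^2\le(2/c)\|f\|^2$ except with probability $c/2$. So the conditional mean of $Y/\|q_b\|^2$ is at least $c^2v/(16\|f\|^2)$. Now apply (2). $\square$

## 4. Few coordinates determine the size of $p$

The usual regularity lemmas [DSTW, MZ] use a decision tree, which may involve doubly exponentially many variables in total. We need one fixed set of exponential size. Step 2 below adapts the hypercontractive argument of Friedgut's junta theorem [Fri].

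**Lemma 3.** *Let $p$ be nowhere zero of degree at most $d$, and put $\kappa=(\varepsilon/d)^d$. There is a set $H\subseteq[n]$ of exponential size such that $W=A_{[n]\setminus H}(p^2)$ satisfies*
$$\mathbb P\big(\kappa^2W\le p^2\le\kappa^{-2}W\big)\ge1-C\varepsilon.$$

*Proof.* Put
$$\tau=\varepsilon(\varepsilon/d)^{8d},\qquad M=\lceil(d/\varepsilon)^2\rceil,\qquad \iota=(\varepsilon\tau^2/d)^M.$$
Note that $1/\iota$ is exponential. Given $H$ and $z\in\{\pm1\}^H$, let $p_z$ be the restriction of $p$ to $x_H=z$. For $i\notin H$, put $u_i(z)=\operatorname{Inf}_i(p_z)/\|p_z\|^2$. Then $0\le u_i\le1$ and $\sum_iu_i\le d$.

Start from $H=\varnothing$. As long as some $i\notin H$ has $\mathbb Eu_i>\iota$, add it to $H$.

*Step 1: the size of $H$.* Reveal the chosen coordinates of a uniform point in order. After $j$ steps, let $W_j$ be the squared norm of the restricted polynomial, $\Phi_j$ its total influence, and $\eta_j$ the influence of the next chosen coordinate. Then $\Phi_j\le dW_j$, and $\Phi_j+\sum_{j'<j}\eta_{j'}$ is a martingale.

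For $\alpha\in4^{\mathbb Z}$, let $E_\alpha$ be the event that some $W_j$ lies in $[\alpha,4\alpha)$. Conditionally on the history at the first such time, the remaining $\eta_j$ have expected sum at most $4d\alpha$. Hence
$$|H|\,\iota\le\mathbb E\sum_j\eta_j/W_j\le4d\sum_\alpha\mathbb P(E_\alpha).$$

Condition on the same history. Paley–Zygmund and (H1) give $p^2\ge W_j/2$ with probability at least $9^{-d}/4$. Markov's inequality gives $p^2>8\cdot9^dW_j$ with probability at most $9^{-d}/8$. Thus
$$\mathbb P(E_\alpha)\le8\cdot9^d\,\mathbb P\big(\alpha/2\le p^2\le32\cdot9^d\alpha\big).$$
Each positive number lies in $O(d)$ of these intervals. So $|H|\le Cd^29^d/\iota$, which is exponential.

*Step 2: the remaining influences are usually all small.* Consider
$$P(z)=\big(\tau\|p_z\|^2,\ (\operatorname{Inf}_ip_z)_{i\notin H}\big).$$
It is nowhere zero, and its coordinates are nonnegative and have degree at most $2d$. Let $U(z)$ be $P(z)/|P(z)|$ with its first coordinate deleted, so that
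$$U_i=u_i\Big/\sqrt{\tau^2+\textstyle\sum_ju_j^2}.$$

Obtain $z'$ from a uniform $z$ by flipping each coordinate independently with probability $1/M$. This is the same as hashing $H$ into $M$ blocks and flipping one random block. Lemma 1 therefore gives
$$\mathbb E|U(z)-U(z')|^2\le2\,\mathbb E\sin^2\angle(P(z),P(z'))\le16\varepsilon,$$
where the first inequality holds because the angle is at most $\pi/2$. By (H2) with $\rho=1-2/M$,
$$\mathbb E\langle U(z),U(z')\rangle\le\tau^{-2}\sum_i(\mathbb Eu_i)^{2/(1+\rho)}\le d\tau^{-2}\iota^{1/M}=\varepsilon.$$
Together these give $\mathbb E|U|^2\le9\varepsilon$. If some $u_i\ge\tau$, then $|U|^2\ge1/2$. So all $u_i<\tau$ except with probability $18\varepsilon$.

*Step 3: conclusion.* Fix $z$ with all $u_i(z)<\tau$. If $\operatorname{Var}p_z\le\varepsilon\|p_z\|^2$, Chebyshev's inequality gives $\mathbb P(|p_z|<\kappa\|p_z\|)\le2\varepsilon$. Otherwise (AC) applies with $\eta=\tau/\varepsilon$ and bounds this probability by $C\varepsilon$. Finally, $\mathbb P(p^2>\kappa^{-2}W)\le\kappa^2$ by Markov's inequality. $\square$

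The function $W$ is positive, depends only on $x_H$, and has degree at most $2d$. Fix an exponential integer $N$, depending only on $d$ and $\varepsilon$, with $N\ge(|H|+2)^{2d}$. Then $N$ bounds both $|H|$ and the number of subsets of $H$ of size at most $2d$.

## 5. A single scale

Let $\Pi$ be the Fourier projection onto degrees at most $D$, where $D$ will be chosen below. For a polynomial $Q$, define the commutator
$$[Q]F=\Pi(QF)-Q\,\Pi F.$$
It has degree at most $D+\deg Q$.

**Lemma 4.** *Let $F=\mathbb E_{I\sim\delta}F_I$, where $\|F_I\|\le B$ and $F_I$ has degree at most $d'$ in the variables $x_I$. Let $\deg Q\le d'$ and $\|Q\|\le B$. If $D\ge d'$, then*
$$\|[Q]F\|\le6B^2\sum_{j>D-d'}(4j+2)^{d'/2}e^{-\delta j/4}.$$
*In particular, suppose that $d'$ and $1/\delta$ are polynomial and that $B$ and $1/\xi$ are exponential. Then a polynomial $D$, depending only on these parameters, ensures $\|[Q]F\|\le\xi$.*

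*Proof.* We have $\hat F_I(S)=0$ unless $|S\cap I|\le d'$. By Cauchy–Schwarz, the degree-$j$ part of $F$ satisfies
$$\|F^{=j}\|^2\le B^2\,\mathbb P(\operatorname{Bin}(j,\delta)\le d')\le B^22^{d'}e^{-\delta j/2}.$$
For $j\le D-d'$ we have $[Q]F^{=j}=0$. For larger $j$, Hölder's inequality and (H1) give
$$\|[Q]F^{=j}\|\le2\|Q\|_{2j+2}\|F^{=j}\|_{2+2/j}\le6B(2j+1)^{d'/2}\|F^{=j}\|.\qquad\square$$

Lemma 4 needs a bound on $\|Q\|$. The next proposition needs no bound on $\|p\|$.

**Proposition 5.** *Let $\deg p\le d$, let $(|H|+2)^{2d}\le N$, and put $W=A_{[n]\setminus H}(p^2)$. Let $T\ge1$ and $\delta,\theta,\zeta\in(0,1/2]$. Suppose that $1/\delta$ is polynomial and that $N,T,1/\theta,1/\zeta$ are exponential.*

*Then there are polynomial integers $D$ and $k\ge2D$, depending only on these numerical parameters, and $I$-invariant sets $K_I\subseteq\Omega$ for $I\subseteq[n]$, with the following properties.*

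*(a) For every $I$,*
$$\mathbb P_{J\sim\delta,\,x}\big(W\le T\text{ on }\mathcal C(I\cup J,x),\ \text{and }x\notin K_I\big)\le3N\theta.$$

*(b) Let $g_I:\Omega\to\{0,1\}$ be $I$-invariant and vanish outside $K_I$, and put $a=\mathbb E_{I\sim\delta}\,g_I$. Then every $k$-wise independent $\mu$ satisfies*
$$\mu\big(|[p]a|>\zeta(1+|p|)\big)\le\zeta.$$

The proof overwrites the coordinates of $H$ in polynomially many rounds while staying inside $\{W\le T\}$. At the end so few coordinates of $H$ remain free that the condition $W\le T$ is itself a low-degree polynomial. The resulting tree is analogous to a Karchmer–Wigderson protocol [KW].

*Proof.* **Step 1: the sets $K_I$.** In Steps 1 and 2 we work in $\{\pm1\}^H$ and replace $I,J$ by their intersections with $H$. Afterwards we identify $K_I$ with its preimage in $\Omega$.

Fix $I$. We grow an $I$-invariant set $X$, starting from $\varnothing$. Call a subcube *alive* if $W\le T$ on it and at most a fraction $1/(2N)$ of its points lie in $X$. While some $z\notin X$ satisfies
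$$\mathbb P_{J\sim\delta}\big(\mathcal C(I\cup J,z)\text{ is alive}\big)<\theta,$$
add all of $\mathcal C(I,z)$ to $X$. Let $K_I$ be the complement of the final $X$. Every point of $K_I$ lies in an alive subcube, so $W\le T$ on $K_I$.

Call a pair $(J,z)$ *charged* if $z$ was added to $X$ and $\mathcal C(I\cup J,z)$ was alive just before that addition. A random pair is charged with probability at most $\theta$.

If $\mathcal C(I\cup J,z)$ started alive and later died, then $(J,z')$ is charged for more than a fraction $1/(2N)$ of its points $z'$. This event therefore has probability at most $2N\theta$. If the subcube is still alive at the end and $z\in X$, then $(J,z)$ is charged. These two cases prove (a).

**Step 2: a short list of moves.** A *move* is a pair $m=(J,y^0)$ with $J\subseteq H$ and $y^0\in\{\pm1\}^J$. Let $Y_m\subseteq\{\pm1\}^J$ be the Hamming ball of radius $d$ about $y^0$, so $|Y_m|\le N$. Write $z^{J\leftarrow y}$ for $z$ with its $J$-coordinates overwritten by $y$. The move is

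- *safe* for $(I,z)$ if $z^{J\leftarrow y}\in K_I$ for all $y\in Y_m$;
- *useful* for $R\subseteq H$ if $|J\cap R|\ge\delta|R|/2$.

Safety is an $I$-invariant condition on $z$.

Choose $J\sim\delta$ and $y^0$ uniformly. If $z\in K_I$, then $\mathcal C(I\cup J,z)$ is alive with probability at least $\theta$. Given such a $J$, each of the at most $N$ points $z^{J\leftarrow y}$ lies in $X$ with probability at most $1/(2N)$, because $X$ is $I$-invariant. So the move is safe with probability at least $\theta/2$.

Put $r=\lceil(8/\delta)\log(4/\theta)\rceil$. If $|R|>r$, Chernoff's bound shows that the move is useful for $R$ except with probability $\theta/4$.

There are at most $8^{|H|}$ triples $(I,z,R)$. By sampling and a union bound, there is an ordered set $\mathcal M$ of at most $\Lambda=\lceil12N/\theta\rceil$ moves with this property: whenever $z\in K_I$ and $|R|>r$, some move in $\mathcal M$ is safe for $(I,z)$ and useful for $R$.

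A polynomial of degree at most $d$ is determined by its values on a Hamming ball of radius $d$. Explicitly, for all $x\in\Omega$,
$$p(x)=\sum_{y\in Y_m}\psi_{m,y}(x)\,p(x^{J\leftarrow y}),\qquad \deg\psi_{m,y}\le d,\quad|\psi_{m,y}|\le N.\tag{3}$$
Indeed, if $y$ differs from $y^0$ exactly on $E$, Möbius inversion gives
$$\psi_{m,y}(x)=\sum_{E\subseteq S\subseteq J,\ |S|\le d}(-1)^{|S\setminus E|}\prod_{i\in S}\mathbf 1[x_i\ne y^0_i].$$

**Step 3: the tree.** Each node $\nu$ carries a set $R_\nu\subseteq H$ and a map $\sigma_\nu:\Omega\to\Omega$ that overwrites the coordinates in $H\setminus R_\nu$ by constants. At the root, $R_\nu=H$ and $\sigma_\nu$ is the identity.

A node is a leaf if $|R_\nu|\le r$. Otherwise it has a child $\nu my$ for every $m=(J,y^0)\in\mathcal M$ useful for $R_\nu$ and every $y\in Y_m$, with
$$R_{\nu my}=R_\nu\setminus J,\qquad \sigma_{\nu my}(x)=(\sigma_\nu x)^{J\leftarrow y}.$$
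The depth is at most $L=\lceil(2/\delta)\log N\rceil$, which is polynomial. So the number of nodes is exponential.

Put $p_\nu=p\circ\sigma_\nu$ and $\psi_{\nu my}=\psi_{m,y}\circ\sigma_\nu$. By (3), for each move $m$ at $\nu$,
$$p_\nu=\sum_y\psi_{\nu my}\,p_{\nu my}.\tag{4}$$

We define $I$-invariant indicators $g_I^\nu$ such that $g_I^\nu(x)=1$ implies $\sigma_\nu x\in K_I$. At the root take $g_I$. At an internal node, set $g_I^{\nu m}(x)=1$ exactly when $g_I^\nu(x)=1$ and $m$ is the first move of $\mathcal M$ that is safe for $(I,\sigma_\nu x)$ and useful for $R_\nu$. Put $g_I^{\nu my}=g_I^{\nu m}$ for every $y$.

Averaging these indicators over $I\sim\delta$ gives functions $a_\nu$ and $a_{\nu m}$ with
$$a_{\rm root}=a,\qquad a_\nu=\sum_ma_{\nu m},\qquad a_{\nu my}=a_{\nu m}.\tag{5}$$

For a leaf $\lambda$, put $\chi_\lambda=\mathbf 1[W\circ\sigma_\lambda\le T]$. It depends only on the coordinates in $R_\lambda$, so it has degree at most $r$. Moreover,
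$$\chi_\lambda a_\lambda=a_\lambda.\tag{6}$$

Averaging $p_\nu^2$ over the coordinates outside $H$ gives $W\circ\sigma_\nu$. Therefore
$$\|\chi_\lambda p_\lambda\|^2\le T,\qquad \|g_I^{\nu'}p_\nu\|^2\le T\quad\text{if $\nu'$ is $\nu$ or a descendant of $\nu$}.\tag{7}$$

**Step 4: good points.** Consider three families of commutators:

- **(C1)** $[\psi_{\nu my}](p_{\nu my}\,a_{\nu my})$, for each non-root node $\nu my$.
- **(C2)** $[\chi_\lambda](\varphi a_\lambda)$, for each leaf $\lambda$. Here $\varphi$ is $1$, or $p_\nu$ for a node $\nu$ on the path from the root to $\lambda$, endpoints included.
- **(C3)** $[\chi_\lambda p_\lambda]a_\lambda$, for each leaf $\lambda$.

There are exponentially many of them. By (7) and $I$-invariance, each satisfies the hypotheses of Lemma 4 with $d'=d+r$ and $B=NT$.

Call $x$ *good* if $|\chi_\lambda p_\lambda|(x)\le B'$ for all leaves $\lambda$, and all these commutators have absolute value at most $\omega$ at $x$. With $k=2(D+d')$, each polynomial involved has the same second moment under $\mu$ as under the uniform measure.

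By (7), Markov's inequality and a union bound, an exponential $B'$ independent of $D$ makes the first condition fail with $\mu$-probability at most $\zeta/2$. For any $\omega$ with $1/\omega$ exponential, Lemma 4 likewise gives a polynomial $D$ for which the second condition fails with $\mu$-probability at most $\zeta/2$.

It now suffices to show that every good $x$ satisfies
$$|[p]a|(x)\le\Gamma\omega\,(1+|p(x)|),\tag{8}$$
with $\Gamma$ exponential and independent of $\omega$ and $D$. We then take $\omega=\zeta/\Gamma$ and choose $D$ last.

**Step 5: proof of (8).** Fix a good $x$. All functions below are evaluated at $x$, after any application of $\Pi$. Define *blocked* recursively:

- A leaf $\lambda$ is blocked if $\chi_\lambda(x)=0$.
- A move $m$ at $\nu$ is blocked if some child $\nu my$ is blocked.
- An internal node is blocked if all its moves are blocked.

We prove three claims by induction from the leaves.

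*(i) If $\nu$ is blocked, then $|\Pi(\varphi a_\nu)|\le\Lambda^L\omega$, where $\varphi$ is $1$ or $p_{\nu'}$ for a node $\nu'$ on the path to $\nu$.*

At a blocked leaf, (6) shows that $\Pi(\varphi a_\lambda)$ equals (C2) at $x$. At a blocked internal node, choose one blocked child for each move. By (5), $a_\nu$ is the sum of the functions attached to these at most $\Lambda$ children. So the bound grows by a factor of at most $\Lambda$ per level.

*(ii) If $\nu$ is unblocked, then $|p_\nu|\le N^{2L}B'$.*

At an unblocked leaf, $|p_\lambda|\le B'$. An unblocked internal node has a move all of whose children are unblocked. By (4), the bound grows by a factor of at most $N^2$ per level.

*(iii) If $\nu$ is unblocked, then $|[p_\nu]a_\nu|\le\Gamma\omega$.*

At an unblocked leaf, (6) shows that this commutator equals (C3) at $x$. At an internal node,
$$[p_\nu]a_\nu=\sum_m[p_\nu]a_{\nu m}.$$
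If $m$ is blocked, apply (i) to a blocked child and (ii) to $\nu$. This gives
$$|[p_\nu]a_{\nu m}|\le(1+N^{2L}B')\Lambda^L\omega.$$
If $m$ is unblocked, all its children are unblocked. From (4) and (5) we have the exact identity
$$[p_\nu]a_{\nu m}=\sum_y\Big([\psi_{\nu my}](p_{\nu my}a_{\nu my})+\psi_{\nu my}\cdot[p_{\nu my}]a_{\nu my}\Big).$$
The first term in each summand is (C1). So if $E$ bounds the quantity in (iii) at the unblocked children, then at $\nu$ it is at most
$$\Lambda\big((1+N^{2L}B')\Lambda^L\omega+N\omega+N^2E\big).$$
Iterating at most $L$ times proves (iii) with an exponential $\Gamma\ge\Lambda^L$ that does not depend on $\omega$ or $D$.

If the root is blocked, (8) follows from (i) with $\varphi=1$ and $\varphi=p$. Otherwise it follows from (iii). $\square$

## 6. Summing over scales: proof of the theorem

Assume $s\le1/\varepsilon$. We show that a polynomial $k$ gives error $O(s\varepsilon)$. Replacing $\varepsilon$ by $\varepsilon/(Cs)$ then proves the theorem.

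### 6.1 There are few scales

First consider a single polynomial $p$, with $H,W,\kappa,N$ as in Section 4. We claim that the values of $W$ are covered by at most $N$ intervals of the form $[w,N^Nw]$. This is a standard determinant argument.

Let $z_1$ minimize $W$, and let $z_{j+1}$ minimize $W$ subject to $W(z_{j+1})>N^NW(z_j)$, for as long as this is possible. The value $W(z)$ is a linear function of the $\pm1$ vector of monomials in $z$ of degree at most $2d$. This vector has at most $N$ entries.

Suppose the vector of $z_{j+1}$ were the first to depend linearly on its predecessors. By Cramer's rule the coefficients would be at most $N!$ in absolute value. Then $W(z_{j+1})\le N\cdot N!\,W(z_j)\le N^NW(z_j)$, a contradiction. So the sequence has at most $N$ terms, which proves the claim.

For $0<\gamma\le1/10$, let $\mathcal T$ be the set of integer powers of $1+\gamma$ that lie in
$$\bigcup_x\Big[\tfrac13\kappa\sqrt{W(x)},\ 2\kappa^{-1}\sqrt{W(x)}\Big].$$
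By the claim, $|\mathcal T|\le CN(N^2+\log(1/\kappa))/\gamma$. We can therefore choose a polynomial integer $\ell$ such that
$$\gamma=\varepsilon/\ell\quad\text{gives}\quad|\mathcal T|\le2^{\ell-1}.$$

### 6.2 Assigning a scale to a subcube

Call a subcube *flat* for a function if the variance of the function on it is at most $\gamma^2$ times its squared mean. Apply Lemma 2 to $p$ and to $W$. It gives $\delta\le1/4$, with $1/\delta$ polynomial, such that for independent $I,J\sim\delta$ and uniform $x$, both of the following hold with probability at least $1-\varepsilon$:

- $\mathcal C(I,x)$ is flat for $p$;
- $\mathcal C(I\cup J,x)$ is flat for $W$.

Set
$$T=27N/\kappa^2,\qquad\theta=\varepsilon/(3N2^\ell),\qquad\zeta=\varepsilon^22^{-\ell-s}.$$
For each $t\in\pm\mathcal T$, apply Proposition 5 to $p/t$, whose associated function is $W/t^2$. Call the resulting sets $K_{I,t}$. The integers $D$ and $k$ do not depend on $t$ or $p$.

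We say that $(I,x)$ has *label* $t\in\pm\mathcal T$ if
$$\mathcal C(I,x)\text{ is flat for }p,\qquad 1\le A_Ip(x)/t<1+\gamma,\qquad x\in K_{I,t}.$$
There is at most one label, and it is $I$-invariant. On a subcube with label $t$,
$$A_I\big((1-p/t)^2\big)\le\gamma^2+\gamma^2(1+\gamma)^2\le4\gamma^2.\tag{9}$$

**Claim.** *With probability $1-O(\varepsilon)$, the pair $(I,x)$ has a label with the same sign as $p(x)$.*

By Lemma 3, the choice of $\delta$, and Chebyshev's inequality on flat subcubes, the following all hold with probability $1-O(\varepsilon)$:

- both subcubes above are flat;
- $p(x)/A_Ip(x)$ and $W(x)/A_{I\cup J}W(x)$ lie in $[1/2,3/2]$;
- $\kappa^2W(x)\le p(x)^2\le\kappa^{-2}W(x)$.

Assume they hold, and let $t\in\pm(1+\gamma)^{\mathbb Z}$ satisfy $1\le A_Ip(x)/t<1+\gamma$. Then $t$ has the sign of $p(x)$, and $|p(x)|/3\le|t|\le2|p(x)|$. Hence $|t|\in\mathcal T$.

On $\mathcal C(I\cup J,x)$, the function $W$ has at most $N$ monomials. Its maximum there is thus at most $\sqrt N$ times its $L^2$ norm there, and so at most
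$$3\sqrt N\,W(x)\le27\sqrt N\,t^2/\kappa^2\le Tt^2.$$
By Proposition 5(a) and a union bound over $t$, the probability that this bound holds while $x\notin K_{I,t}$ is at most $2^\ell\cdot3N\theta=\varepsilon$. This proves the claim.

### 6.3 The superposition

Carry out this construction for each $p_i$, with the same numerical parameters. We obtain scale sets $\mathcal T_i$ and labels $t_i(I,x)$. Let $g_I(x)$ be the indicator that all $s$ labels exist and $G(\operatorname{sgn}t_1,\dots,\operatorname{sgn}t_s)=1$. Put $a=\mathbb E_{I\sim\delta}\,g_I$. By the claim,
$$0\le a\le1,\qquad\mathbb Ea\ge\mathbb Ef-Cs\varepsilon.\tag{10}$$

For $1\le i\le s$, a word $w\in\{\pm1\}^i$ and a scale $t\in w_i\mathcal T_i$, define
$$a_{w,t}=\mathbb E_I\Big[g_I\,\mathbf 1\big[(\operatorname{sgn}t_1,\dots,\operatorname{sgn}t_i)=w,\ t_i=t\big]\Big],\qquad b_{w,t}=(1-p_i/t)\,a_{w,t}.$$
For fixed $i$, the events in these indicators are disjoint. Jensen's inequality and (9) give
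$$\Big\|\sum_{w\in\{\pm1\}^i}\sum_t|b_{w,t}|\Big\|^2\le4\gamma^2.\tag{11}$$

Let $\mu$ be $k$-wise independent. There are at most $2^{s+\ell}$ pairs $(w,t)$. By Proposition 5(b), there is a set $\mathcal E$ with $\mu(\mathcal E)\le\varepsilon^2$ outside which
$$|[p_i/t]a_{w,t}|\le\zeta(1+|p_i/t|)\quad\text{for all pairs }(w,t).$$
Note that $\Pi b_{w,t}-(1-p_i/t)\Pi a_{w,t}=-[p_i/t]a_{w,t}$. So if $x\notin\mathcal E$ and $p_i(x)/t<0$, then
$$\Big|\Pi a_{w,t}(x)-\frac{\Pi b_{w,t}(x)}{1+|p_i(x)/t|}\Big|\le\zeta.\tag{12}$$

We sum (12) over $t$ by the Rademacher–Menshov argument. Number the scales in $w_i\mathcal T_i$ in order of decreasing $|t|$. For a dyadic interval $Q\subseteq\{1,\dots,2^{\ell-1}\}$, let $b_{w,Q}$ be the sum of $b_{w,t}$ over the scales numbered by $Q$. Put
$$Z_i=\ell\sum_{w\in\{\pm1\}^i}\sum_Q(\Pi b_{w,Q})^2.$$
This polynomial has degree at most $2D\le k$. There are $\ell$ dyadic levels, each consisting of disjoint intervals, and $\Pi$ is an $L^2$ contraction. So (11) gives
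$$\mathbb E_\mu Z_i=\mathbb EZ_i\le4\ell^2\gamma^2=4\varepsilon^2.\tag{13}$$

Every initial segment of scales is a disjoint union of at most $\ell$ dyadic intervals. Hence every initial partial sum of $\Pi b_{w,t}(x)$ has absolute value at most $\sqrt{Z_i(x)}$. The weights $1/(1+|p_i(x)/t|)$ lie in $(0,1)$ and decrease along the ordering. Summation by parts gives
$$\Big|\sum_t\frac{\Pi b_{w,t}(x)}{1+|p_i(x)/t|}\Big|\le\sqrt{Z_i(x)}.\tag{14}$$

Now suppose that $x\notin\mathcal E$ and $f(x)=0$. Put $\xi_i=\operatorname{sgn}p_i(x)$ and $w^i=(\xi_1,\dots,\xi_{i-1},-\xi_i)$. Every sign pattern accepted by $G$ differs from $\xi$, so it begins with exactly one of the words $w^i$. Therefore, as functions on $\Omega$,
$$a=\sum_{i=1}^s\sum_ta_{w^i,t}.$$
Every term in this sum has $p_i(x)/t<0$. By (12) and (14),
$$|\Pi a(x)|\le\sum_{i=1}^s\sqrt{Z_i(x)}+\varepsilon^2.\tag{15}$$

Finally, $\mathbb E_\mu\Pi a=\mathbb Ea$ and $\mathbb E_\mu(\Pi a)^2\le\|a\|^2\le\mathbb Ea\le1$. By Cauchy–Schwarz, $\mathbb E_\mu[\mathbf 1_{\mathcal E}|\Pi a|]\le\varepsilon$. Using (13), (15) and $f\,\Pi a\le\frac12(f+(\Pi a)^2)$, we get
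$$\mathbb Ea=\mathbb E_\mu[f\,\Pi a]+\mathbb E_\mu[(1-f)\Pi a]\le\tfrac12\big(\mathbb E_\mu f+\mathbb Ea\big)+2s\varepsilon+\varepsilon^2+\varepsilon.$$
With (10), this gives $\mathbb E_\mu f\ge\mathbb Ef-Cs\varepsilon$. The same argument for $1-G$ gives the opposite inequality. $\blacksquare$

## 7. Proof of the corollary

**Part 1.** The standard construction by polynomial evaluation over a finite field produces $k$-wise independent bits from a seed of length $O(k\log n)$.

**Part 2.** Assume $p$ is nonconstant. Choose $\eta>0$ so that $\{|p|\le\eta\}$ has Gaussian measure at most $\varepsilon$. Let $X_M\in\mathbb R^n$ have independent coordinates, each a sum of $M$ independent signs divided by $\sqrt M$.

Apply the theorem and (1) to $\mathbf 1[p(X_M)+\eta\ge0]$, and average the majorant over permutations within each block of signs. This gives a polynomial $u_M$ on $\mathbb R^n$, of degree at most $k=(d/\varepsilon)^{O(1)}$, that majorizes $\mathbf 1_{p+\eta\ge0}$ on the support of $X_M$. It satisfies
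$$\mathbb Eu_M(X_M)\le\mathbb P(p(X_M)+\eta\ge0)+\varepsilon.$$

By (H1) and Hölder's inequality, $\|u_M(X_M)\|_2\le3^k\|u_M(X_M)\|_1\le2\cdot3^k$. The moments of $X_M$ converge to the Gaussian moments, whose moment matrix is positive definite. So the coefficients of $u_M$ are bounded for large $M$, and a subsequence converges to a polynomial $u$.

The supports of $X_M$ become dense in $\mathbb R^n$. Hence $u\ge0$ everywhere, and $u\ge1$ on the open set $\{p>-\eta\}$. The Gaussian mean of $u$ exceeds that of $\mathbf 1_{p\ge0}$ by at most $2\varepsilon$. Construct $u'$ in the same way for $-p$. Take $f_+=u$ and $f_-=1-u'$, and rescale $\varepsilon$.

**Part 3.** We use the following result [BRS, Tar]. For any distribution and any $\eta\in(0,1/2)$, a constant-depth circuit with at most $S$ wires agrees, with probability at least $1-\eta$, with a real polynomial of degree $(\log(S/\eta))^{O(1)}$.

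Apply this to each circuit feeding the threshold gate, with $\eta=\varepsilon/S$ and with the average of $\mu$ and the uniform distribution. Under both distributions, the whole function then agrees with a single PTF of degree $(\log(S/\varepsilon))^{O(1)}$, except with probability $2\varepsilon$. Apply the theorem to that PTF and rescale $\varepsilon$. $\square$
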